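# Electric correlators and Haldane relations for interacting dimers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study close-packed dimers on the square lattice with a weak attractive plaquette interaction. Giuliani, Mastropietro and Toninelli proved that the amplitude $A$ of the height fluctuations equals the exponent $\nu$ of the dimer correlation. We extend this Haldane relation to a continuous family of non-local observables. For small $\alpha$, the lattice operator $e^{i\alpha h(x)}$ has scaling dimension $\nu\alpha^2/(4\pi^2)$, and its multipoint correlations have the Coulomb gas form with a power-law error. This proves, in the attractive case, a conjecture of those authors. As a consequence, we obtain the Haldane relation, and its analogue for higher harmonics, for dimer models with a hard core whose amplitude is arbitrarily close to zero. The proof combines known bounds on the second and fourth cumulants of the height with reflection positivity and the FKG inequality.

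## 1. Introduction

Many critical planar models are expected to be described by a massless Gaussian field. This description makes two different claims. The first is that the height function, averaged against test functions, becomes Gaussian. The second is that exponentials of the height at single lattice points behave like exponentials of the Gaussian field. The critical exponents come from the second claim, which does not follow from the first. Indeed, the expectations involved vanish like a power of the distance, far below the resolution of a central limit theorem.

In this paper we prove the second claim, for small charges, in a dimer model with no known exact solution.

### 1.1. Electric operators

If $\phi$ is Gaussian with covariance $-\frac{A}{2\pi^2}\log|x-y|$, the two-point function of the renormalized exponential $e^{i\alpha\phi}$ is proportional to $|x-y|^{-A\alpha^2/(2\pi^2)}$. A local dimer observable should contain the charges $\alpha=2\pi m$, $m\in\mathbb Z$. Its correlation should then contain oscillating harmonics decaying as $|x-y|^{-2\nu_m}$, with
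$$\nu_m=m^2A. \tag{1.1}$$
These are Haldane's predictions [Ha]. The *electric operator* $e^{i\alpha h(x)}$ is non-local in the dimers and gives access to fractional charges. For small $\alpha$ one expects
$$\mathbb E\,e^{i\alpha(h(x)-h(y))}\sim \mathrm{const}\,|x-y|^{-A\alpha^2/(2\pi^2)}. \tag{1.2}$$

### 1.2. Previous results

For non-interacting dimers, (1.2) is due to Pinson [Pi] and Dubédat [Du]. For a weak plaquette interaction, Giuliani, Mastropietro and Toninelli proved the Gaussian limit in [GMT1], and the case $m=1$ of (1.1) in [GMT2]. Both results were extended to general tilts and weak interactions in [GMT3], and to weakly non-planar graphs in [GRT]. In these works $A$ is close to $1$. Renormalization methods have since been applied to interactions that are only typically small [LL], and to the free energy near the frozen phase [GMRT].

Formula (1.2) was conjectured for the interacting model in [GMT1, Remark 2]. The cumulant bounds obtained there grow too fast with the order to be summed. The problem is discussed again in the introduction of [GMT3].

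For the integrable six-vertex model, the Gaussian limit is now known far from the free fermion point [DKLM, OA]. The random-cluster representation then gives critical exponents [C+] and, at one special point, the polarization correlation [AT]. We know of no earlier proof, for a non-integrable dimer model, of (1.2), of (1.1) with $m\ge2$, or of (1.1) with $A$ far from $1$.

### 1.3. The method

We observe the height, with a large added noise, at many points on a circle around each insertion. Reflection positivity shows that the height, conditioned on a half-plane, is nearly harmonic. A martingale argument then shows that the observations are nearly Gaussian in total variation. Finally, the FKG inequality allows us to replace each electric operator by a function of the observations on its own circle. Every error is a negative power of the distance.

Several ingredients are borrowed:

- reflection positivity [FILS], in the form used for dimers in [HL];
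- the use of positivity to obtain harmonicity, which appears in [DKLM];
- monotonicity of perturbed dimer heights [LT], and Newman's covariance inequality [Ne];
- noisy observation of a field, as in stochastic localization [EM];
- the hard-rod change of variables from one-dimensional quantum systems [GS, AB, CH].

### 1.4. Summary

Section 2 defines the model and states the results. Section 3 establishes the two positivity properties, and Section 4 treats conditioning on a half-plane. Section 5 compares the observations with a Gaussian reference model. The two theorems are proved in Sections 6 and 7. Appendix A contains the martingale lemma.

## 2. Model and results

We label the faces of the square lattice by their centers $x\in\mathbb Z^2\subset\mathbb C$. We set $\varepsilon(x)=1$ or $-1$ according to whether the sum of the coordinates of $x$ is even or odd, and call $x$ even or odd accordingly. Let $e(x)$ be the top edge of the face $x$. The vertices are colored so that the left endpoint of $e(x)$ is black when $x$ is even.

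On a square torus of even side, a perfect matching $M$ has weight
$$e^{\lambda H(M)}\prod_{e\in M}t_e .$$
Here $H(M)$ counts the faces carrying two parallel dimers. Vertical edges have $t_e=1$, and horizontal edges have $t_e=1\pm\mathsf m$ in alternate columns. Following [GMT1], we send the side to infinity and then $\mathsf m\downarrow0$. The limit state is denoted by $\mathbb P$, and its expectation by $\mathbb E$. Semicolons denote joint cumulants.

The height $h$ changes by $\pm(\mathbf 1_e-\frac14)$ across an edge $e$, with the plus sign when the white endpoint is on the right. We require only $h(0)\in\mathbb Z$, so $M$ determines $h$ up to an integer.

We use the following known facts, valid for $|\lambda|\le\lambda_0$ with $\lambda_0$ small.

**(K0)** The state $\mathbb P$ exists, is a translation invariant Gibbs state, and gives probability $1/4$ to each edge. For fixed $\mathsf m>0$, truncated dimer correlations on the torus decay faster than any power, uniformly in the side.

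**(K1)** One has $\|h(x)-h(y)\|_4^2\le C\log(2+|x-y|)$.

**(K2)** There are $A=A(\lambda)\in[\frac12,\frac32]$, $\theta\in(0,1]$ and $\beta\ge0$ with the following property. Put $g=A/(2\pi^2)$. If the faces involved have mutual distances in $[\delta,D]$, then
$$\Big|\mathbb E[h(x_1)-h(x_2);h(x_3)-h(x_4)]-g\log\frac{|x_1-x_4||x_2-x_3|}{|x_1-x_3||x_2-x_4|}\Big|\le C(D/\delta)^\beta\delta^{-\theta},$$
$$\big|\mathbb E[h(x_1)-h(x_2);\dots;h(x_7)-h(x_8)]\big|\le C(D/\delta)^\beta\delta^{-\theta}.$$

For (K0) see [GMT1, Sect. 1.1] and [GMT2, Sect. 2]. The bound (K1) follows from [GMT1, Thm. 1]. The bounds (K2) are a weak form of the estimates by which the Gaussian limit is proved in [GMT1, Sect. 7]; see also [GMT3, Thm. 2] and [GRT, Thm. 2 and Sect. 6]. Finally, [GMT2, Thm. 1] states that $A$ equals the dimer exponent $\nu=\nu(\lambda)$.

A *local observable* $O$ is a real function of finitely many edges. We write $O(x)$ for its translate by $x$.

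**Theorem 1.** *Let $0\le\lambda\le\lambda_0$. There are $0<c'\le c\le\frac12$ and $\alpha_0\in(0,\pi)$, with $g\alpha_0^2\le c/2$, such that the following holds. To each local observable $O$ corresponds a continuous function $Z_O$ on $[-\alpha_0,\alpha_0]$, with $Z_O(0)=\mathbb EO$ and $Z_O(-\alpha)=\overline{Z_O(\alpha)}$. The function $Z_1$ has no zeros.*

*Fix $p\ge2$, $R\ge1$ and local observables $O_1,\dots,O_p$. Suppose that $L\le|x_j-x_l|\le RL$ for $j\ne l$, that $|\alpha_j|\le\alpha_0$, and that $\sum_j\alpha_j=0$. Then*
$$\mathbb E\prod_{j=1}^pO_j(x_j)e^{i\alpha_jh(x_j)}=\prod_{j=1}^pZ_{O_j}\big(\varepsilon(x_j)\alpha_j\big)\prod_{j<l}|x_j-x_l|^{\nu\alpha_j\alpha_l/(2\pi^2)}+O(L^{-c}). \tag{2.1}$$
*If instead $\alpha_0<\max_j|\alpha_j|\le\pi$, the left side is $O(L^{-c'})$. Both estimates are uniform in the points and the charges.*

In particular, for $|\alpha|\le\alpha_0$,
$$\boxed{\ \mathbb E\,e^{i\alpha(h(x)-h(0))}=\frac{Z_1(\varepsilon(x)\alpha)\,Z_1(-\alpha)}{|x|^{2\nu(\alpha/2\pi)^2}}\,\big(1+O(|x|^{-c/2})\big).\ }$$
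This is (1.2), with a non-zero constant.

Our second result concerns strong interactions. Let $M_0=\{e(x):x\text{ even}\}$ be the brick-wall matching, and let $\eta_x$ be the indicator of $e(x)\in M\triangle M_0$. Given an integer $q\ge2$, consider the dimer model with the hard core
$$\eta_x\,\eta_{x+(0,d)}=0\qquad\text{for all }x\text{ and }1\le d\le 2q-2, \tag{2.2}$$
and with the formal weight
$$\exp\Big\{\lambda H(M)-\lambda\sum_x\eta_x\,\eta_{x+(0,2q-1)}\Big\}. \tag{2.3}$$

**Theorem 2.** *Let $0\le\lambda\le\lambda_0$. The model (2.2)–(2.3) has a Gibbs state $\mathbb P_q$, invariant under color-preserving translations, for which*
$$\operatorname{Var}_q\big(h(X)-h(0)\big)=\Big(\frac{A_q}{\pi^2}+o(1)\Big)\log|X|,\qquad A_q=\frac{A(\lambda)}{q^2}. \tag{2.4}$$
*Given $m_0\ge1$, for all large $q$ there are $B_1,\dots,B_{m_0}>0$ such that, for even faces $X=(X_1,X_2)$,*
$$\mathbb E_q[\mathbf 1_{e(0)};\mathbf 1_{e(X)}]=\sum_{m=1}^{m_0}\frac{B_m\cos(\pi mX_2/q)}{(X_1^2+X_2^2/q^2)^{\nu_m}}+O\big(|X|^{-2\nu_{m_0+1}}\big), \tag{2.5}$$
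*where*
$$\boxed{\ \nu_m=m^2A_q.\ }$$

The case $m=1$ is the relation of [GMT2], now at amplitudes arbitrarily close to $0$.

### 2.1. Limitations and outlook

The sign $\lambda\ge0$ is needed for both positivity properties of Section 3. The smallness of $\lambda$ is needed only for (K0)–(K2), and for writing $\nu$ in place of $A$.

Our $\alpha_0$ is small. We do not reach the charge $\alpha=\pi$, which enters Kadanoff's polarization relation (see [GMT3]).

The models of Theorem 2 are obtained from the weakly interacting model by a non-local change of variables. The theorem says nothing about the plaquette model at large $\lambda$.

## 3. Reflection positivity and monotonicity

By a *line* we mean a vertical line $\ell$ through face centers. Let $\mathcal F_\ell$ be generated by the edges to the left of $\ell$ or crossed by it. Reflection in $\ell$ is denoted by $x\mapsto x^*$ on points and by $\Theta$ on observables. It exchanges the colors and reverses the orientation, so
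$$\Theta\big(h(x)-h(y)\big)=h(x^*)-h(y^*).$$

**Lemma 1.** *Let $F\in L^2$ be real and depend only on edges to the right of $\ell$ or crossed by it. Then $\|\mathbb E[F|\mathcal F_\ell]\|_2^2\le\mathbb E[F\,\Theta F]$.*

*Proof.* On the torus, $\ell$ and the antipodal line divide the vertices into two mirror halves. Fix the occupation of the crossed edges. The weight then has the form
$$f\cdot\Theta f\cdot\prod_e\big(1+(e^\lambda-1)\mathbf 1_e\,\Theta\mathbf 1_e\big),$$
where $f$ depends on the right half, and $e$ runs over the vertical edges of that half adjacent to the two lines. Since $e^\lambda\ge1$, expanding the product writes the expectation of $F\,\Theta F$ as a sum of squares.

This positivity and the $\Theta$-invariance pass to $\mathbb P$, and then to $L^2$ by density. For $\mathcal F_\ell$-measurable $G$, the Cauchy–Schwarz inequality for this positive form gives
$$(\mathbb E\,FG)^2\le\mathbb E[F\,\Theta F]\,\mathbb E[G\,\Theta G]\le\mathbb E[F\,\Theta F]\,\|G\|_2^2.\qquad\square$$

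Let $\mathbb M$ be the infinite measure on height functions given by $\mathbb P$ for the matching and counting measure for $h(0)\in\mathbb Z$. It is essential below that the additive constant is not fixed.

**Lemma 2.** *For each finite non-empty set $B$ of faces, the function $\rho(u)=\mathbb M(h|_B=u)$ satisfies $\rho(u\vee v)\rho(u\wedge v)\ge\rho(u)\rho(v)$.*

*Proof.* On the torus the height has two integer periods, which have mean zero by symmetry. The variance of a period is the covariance of its expressions along two antipodal cycles. By (K0), this tends to zero at fixed $\mathsf m>0$. We may therefore restrict to single-valued heights.

Single-valued heights are closed under $\vee$ and $\wedge$. The factor $\prod_{e\in M}t_e$ is the exponential of an affine function of $h$. Let $e,e'$ be opposite sides of a face $x$, and let $x',x''$ be the faces across them. With a common sign,
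$$\mathbf 1_e=\tfrac14\pm(h(x')-h(x)),\qquad \mathbf 1_{e'}=\tfrac14\pm(h(x'')-h(x)).$$
Hence $\mathbf 1_e\mathbf 1_{e'}=\min(\mathbf 1_e,\mathbf 1_{e'})$ equals an affine function minus $\frac12|h(x')-h(x'')|$, and so is supermodular.

For $\lambda\ge0$ the weight thus satisfies the stated inequality. The four functions theorem [AD] shows that the inequality survives summation over the heights outside $B$. It also survives the two limits. $\square$

Recall that a probability measure is *associated* if increasing functions have non-negative covariance. We say that $\Lambda$ *dominates* a complex function $F$ if $\Lambda\pm\operatorname{Re}F$ and $\Lambda\pm\operatorname{Im}F$ are increasing. If $\Lambda,\Lambda'$ dominate $F,F'$, then under an associated measure
$$|\operatorname{Cov}(F,F')|\le4\operatorname{Cov}(\Lambda,\Lambda'). \tag{3.1}$$
This is Newman's inequality [Ne]. For real $F,F'$ it holds without the factor $4$: add the inequalities $\operatorname{Cov}(\Lambda+F,\Lambda'\pm F')\ge0$ and $\operatorname{Cov}(\Lambda-F,\Lambda'\mp F')\ge0$.

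## 4. Conditioning on a half-plane

In Sections 4–6, $L$ is large and $n=\lfloor L^\kappa\rfloor$, where $\kappa\in(0,\frac1{100})$ is small. Constants may depend on $\lambda,p,R$ and the $O_j$. Exponents do not depend on $p,R$ or the $O_j$. We write $a\lesssim b$ for $a\le C(\log L)^Cb$.

A quantity is *negligible* if it is $O(n^{b}L^{-a})$, with $a,b>0$ independent of $\kappa$. This property is preserved by square roots and by multiplication by fixed powers of $n$. Only finitely many such operations occur. We fix $\kappa$ at the end, so that all the resulting negligible quantities are $O(1/n)$.

For $z\in\mathbb C$, let $h(z)$ be the height of the face containing $z$, and put $h(\mu)=\int h\,d\mu$. A family of probability measures $\mu_i$ is *well spread* if independent points $Z_i\sim\mu_i$ satisfy
$$\operatorname{Prob}(|Z_i-Z_j|\le t)\le n^{60}t/L,\qquad \operatorname{Prob}(|Z_i-Z_j|\ge t)\le n^{60}L/t$$
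for all $i\ne j$ and $t>0$.

**Lemma 3.** *For well spread families, the cumulant $\mathbb E[h(\mu_1-\mu_2);\dots;h(\mu_7-\mu_8)]$ is negligible. Moreover, up to a negligible error,*
$$\mathbb E[h(\mu_1-\mu_2)\,h(\mu_3-\mu_4)]=-g\iint\log|z-z'|\,(\mu_1-\mu_2)(dz)\,(\mu_3-\mu_4)(dz').$$

*Proof.* Each expression is the average over the $Z_i$ of its version for point masses. Put $\tau=\theta/(4\beta+2)$. If all distances lie in $[L^{1-\tau},L^{1+\tau}]$, then (K2) gives an error $O(L^{-\theta/2})$. This includes the error from rounding to face centers.

The complementary event has probability $O(n^{60}L^{-\tau})$. By (K1) and the two tail bounds, all the integrands have second moment $\lesssim1$. The Cauchy–Schwarz inequality concludes the proof. $\square$

Let $x$ be a face center at distance $d$ to the right of a line $\ell$. Let $\pi_{x,\ell}$ be the harmonic measure of $\ell$ seen from $x$, which is a Cauchy law of scale $d$. The Poisson formula gives
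$$\int\log|z-z'|\,\pi_{x,\ell}(dz)=\log\max\big(|x-z'|,|x^*-z'|\big). \tag{4.1}$$

**Lemma 4.** *If $n^{-51}L\le d\le n^3L$, then $\|\mathbb E[h(x)-h(\pi_{x,\ell})|\mathcal F_\ell]\|_2$ is negligible.*

*Proof.* Write $\pi=\pi_{x,\ell}$. By Lemma 1, the squared norm is at most $\mathbb E[h(\delta_x-\pi)h(\delta_{x^*}-\pi)]$. Apply Lemma 3. By (4.1), each of the four logarithmic integrals equals $\log2d$, so they cancel. $\square$

## 5. The Gaussian reference model

Let $x_1,\dots,x_p$ be as in Theorem 1, and fix any radius
$$r\in[L/(4n),\,L/n].$$
Let $\gamma_j$ be the uniform measure on the circle of radius $r$ about $x_j$. On this circle place $n$ equally spaced points, rotated by an independent uniform angle.

Put $s=Ln^{-12}$. The abscissa of one such point falls within $2s$ of that of another, or of that of some $x_l$, with probability $O(n^{-5})$ per pair. There are $O(n^2)$ pairs, so we can fix angles for which this never happens. Round the points to face centers $z_a^j$, $1\le a\le n$.

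The observations are
$$y^j_a=h(z^j_a)+\sigma\xi^j_a,\qquad \sigma=n^{3/8},$$
where the $\xi$'s are independent standard Gaussians. We write $y^j=(y^j_a)_a$ and $y=(y^j)_j$. A bar denotes the average over $a$.

We also fix an index $j_0$ and a face $z_0$ at bounded distance from $x_{j_0}$, and introduce the auxiliary observation
$$y_0=h(z_0)+\sigma_0\xi_0,\qquad\sigma_0=n^{1/16}.$$

The reference model is
$$\hat y^j_a=U+\Gamma_j+\zeta^j_a,\qquad \hat y_0=U+\Gamma_{j_0}+\zeta_0.$$
Here $U,\Gamma,\zeta_0,\zeta^1,\dots,\zeta^p$ are independent, and $U$ is uniform on $[0,1]$. The others are centered Gaussian, with $\operatorname{Var}\zeta_0=\sigma_0^2$ and
$$\operatorname{Var}\Gamma_j=g\log\frac Lr,\qquad\operatorname{Cov}(\Gamma_j,\Gamma_l)=g\log\frac L{|x_j-x_l|}\quad(j\ne l),$$
$$\operatorname{Cov}(\zeta^j_a,\zeta^j_b)=\sigma^2\delta_{ab}-g\log\big|1-\varrho\, e^{2\pi i(a-b)/n}\big|,\qquad\varrho=1-n^{-3}.$$
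The logarithmic term in the last line is positive semidefinite, as its Fourier series shows. Its row sums equal $-g\log(1-\varrho^n)=O(\log n)$. The off-diagonal covariances of $\Gamma$ are bounded. Thus, for large $L$,
$$\|\bar\zeta^j\|_2\le Cn^{-1/8},\qquad\operatorname{Cov}\Gamma\ge\tfrac g2(\log n)\,I. \tag{5.1}$$

**Proposition 1.** *Consider $(y_0,y)$ and $(\hat y_0,\hat y)$ modulo the addition of a common integer to all coordinates. Their laws are at total variation distance $\lesssim n^{-1/8}$.*

*Proof.* Relabel the $pn+1$ sites as $z_i$, and their noise levels as $\sigma_i$. Their abscissae are at least $s$ apart.

*Step 1: an approximate martingale.* Let $w$ be the even integer nearest to $Ln^{-50}$. Take the lines whose abscissae are multiples of $w$, and delete those at distance less than $w$ from some $z_i$. From the remaining lines choose consecutive ones $\ell_0,\dots,\ell_K$, such that $\ell_0$ is at distance $n^2L+O(w)$ to the left of $x_1$, and $\ell_K$ is the first to the right of all sites. The strips between them have width at most $3w$, and $K\le Cn^{52}$.

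Put $\mu_{i,k}=\pi_{z_i,\ell_k}$ if $z_i$ is to the right of $\ell_k$, and $\mu_{i,k}=\delta_{z_i}$ otherwise. Choose a face $o$ on $\ell_0$ with both coordinates even, so that $h(o)\in\mathbb Z$. Define
$$S^i_k=\frac{h(\mu_{i,k})-h(o)}{\sigma_i},\qquad D_k=S_k-S_{k-1},\qquad Q=\sum_kD_kD_k^{T}.$$
The process $S_k$ is adapted to $\mathcal F_k=\mathcal F_{\ell_k}$. Modulo a common integer, the observations are $\sigma_i(S_K^i+\xi_i)$.

Write $\sigma_iD^i_k=[h(z_i)-h(\mu_{i,k-1})]-[h(z_i)-h(\mu_{i,k})]$. Lemma 4 and the tower property show that $\|\mathbb E[D^i_k|\mathcal F_{k-1}]\|_2$ is negligible. Consequently $\mathbb E[D^i_kD^j_l]$ is negligible whenever $k\ne l$.

*Step 2: size of the increments.* Let $v_{ik}=w/(w+d_{ik})$, where $d_{ik}$ is the distance from $z_i$ to the strip between $\ell_{k-1}$ and $\ell_k$. We claim that
$$\|D^i_k\|_4^2\lesssim\sigma_i^{-2}v_{ik}. \tag{5.2}$$
If $z_i$ is to the left of the strip, the increment vanishes. If it is inside the strip, use (K1). Otherwise, let $d<d'$ be its distances from the two boundary lines. By Lemma 3 and (4.1), $\sigma_iD_k^i$ has variance $g\log(d'/d)\le Cv_{ik}$ and fourth cumulant zero, up to negligible errors. This proves (5.2).

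We have $\sum_kv_{ik}\lesssim1$. For each $k$, all indices $i$ except at most one satisfy $v_{ik}\le Cw/s\le Cn^{-38}$. Since $\mathbb E|D_k|^3\le(\sum_i\|D^i_k\|_4^2)^{3/2}$, it follows that
$$\sum_k\mathbb E|D_k|^3\lesssim\sum_i\sigma_i^{-3}+n^{52}(n\cdot n^{-38})^{3/2}\lesssim n^{-1/8}.$$

*Step 3: concentration of $Q$.* By (5.2), $\|Q_{ii}\|_2\lesssim\sigma_i^{-2}$.

Now take $i\ne j$ and $k<l$. The covariance of $D^i_kD^j_k$ and $D^i_lD^j_l$ is a fourth cumulant plus two products of covariances between the steps $k$ and $l$. The products are negligible by Step 1. If none of the four increments vanishes identically, then among the eight measures involved only $\mu_{i,l}$ and $\mu_{j,l}$ can be point masses. The family is therefore well spread, and the cumulant is negligible.

The terms with $k=l$ contribute $\lesssim\sum_kv_{ik}v_{jk}\lesssim n^{-38}$ to $\operatorname{Var}Q_{ij}$. In Hilbert–Schmidt norm we obtain
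$$\mathbb E\|Q-\mathbb EQ\|^2\lesssim\sum_i\sigma_i^{-4}+n^{-1}\lesssim n^{-1/4}.$$
By Lemma 7 in Appendix A, we may replace $S_K+\xi$ by $S_0+(I+\mathbb EQ)^{1/2}\xi$. The cost in total variation is $\lesssim n^{-1/8}$.

*Step 4: identification of the Gaussian vector.* Let $*$ denote reflection in $\ell_0$, so that $|z_i-z_j^*|=2n^2L(1+O(n^{-2}))$. For $i\ne j$, Step 1, Lemma 3 and (4.1) give, up to negligible errors,
$$\sigma_i\sigma_j\,\mathbb EQ_{ij}=g\log\frac{|z_i-z_j^*|}{|z_i-z_j|}=g\log(2n^2)+g\log\frac L{|z_i-z_j|}+O(n^{-2}).$$
In the same way, $\|h(\mu_{i,0})-h(\mu_{0,0})\|_2=O(1/n)$.

For distinct sites, the covariance of the corresponding coordinates of $(\hat y_0,\hat y)-U$ is $g\log(L/|z_i-z_j|)+O(1/n)$. Let $V$ be an independent centered Gaussian of variance $g\log(2n^2)$. Divide the coordinates of $(\hat y_0,\hat y)-U+V$ by the $\sigma_i$. The resulting covariance matrix is at least $I$. Its diagonal differs from that of $I+\mathbb EQ$ by $\lesssim\sigma_i^{-2}$. Hence the two matrices differ by $\lesssim n^{-1/8}$ in Hilbert–Schmidt norm.

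By (A.1), the observations are, modulo a common integer, within $\lesssim n^{-1/8}$ of
$$(\hat y_0,\hat y)-U+\big[V+h(\mu_{0,0})-h(o)\big],$$
where $h$ is independent of the Gaussian variables. By Poisson summation, $V$ modulo $1$ is within $C(2n^2)^{-A}\le C/n$ of the uniform law. The bracket may therefore be replaced by $U$. $\square$

We also record that
$$\|\bar y^j-h(\gamma_j)\|_2\lesssim n^{-1/8}. \tag{5.3}$$
Indeed, for $a\ne b$, Lemma 3 shows that $h(z_a^j)-h(\gamma_j)$ and $h(z_b^j)-h(\gamma_j)$ have covariance $-g\log|1-e^{2\pi i(a-b)/n}|$, up to a negligible error. These numbers sum to $-g\log n$ over $b\ne a$. The diagonal terms are $\lesssim1$ by (K1), and the averaged noise has variance $\sigma^2/n=n^{-1/4}$.

## 6. Proof of Theorem 1

Let $\langle\cdot\rangle_y$ be the probability measure proportional to
$$\exp\Big\{-\frac1{2\sigma^2}\sum_{j,a}\big(h(z^j_a)-y^j_a\big)^2\Big\}\,\mathbb M(dh).$$
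Define $\langle\cdot\rangle_{y^j}$ in the same way, using only the $j$-th circle. The added factor is a product over sites. By Lemma 2 and the FKG theorem [FKG], both measures are associated on functions of finitely many heights. Each height has Gaussian tails under these measures.

If $\Psi(h,y)$ is unchanged when a common integer is added to $h$ and $y$, then
$$\mathbb E\,\Psi(h,y)=\mathbb E\,\langle\Psi(\cdot,y)\rangle_y. \tag{6.1}$$
To see this, integrate $\Psi$ against the joint infinite measure of $(h,y)$ over a fundamental domain for the integer shifts. The domain $\{h(0)=0\}$ gives the left side, and the domain $\{y^j_1\in[0,1)\}$ gives the right side. The same argument applies to conditioning on $y^j$ alone.

**Lemma 5.** *If $x$ is at bounded distance from $x_j$, then $\|\langle h(x)\rangle_y-\bar y^j\|_2\lesssim n^{-1/96}$.*

*Proof.* Take $z_0=x$ and $j_0=j$. Let $\Phi(y)$ be the sign of $\langle h(x)\rangle_y-\bar y^j$, which is invariant under integer shifts. By (6.1),
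$$\|\langle h(x)\rangle_y-\bar y^j\|_1=\mathbb E[(y_0-\bar y^j)\Phi(y)].$$
In the reference model the right side equals $-\mathbb E[\bar\zeta^j\Phi(\hat y)]=O(n^{-1/8})$. In both models, $y_0-\bar y^j$ has $L^4$ norm $\lesssim\sigma_0$. By Proposition 1 and Hölder's inequality, the two expectations differ by $\lesssim\sigma_0n^{-3/32}=n^{-1/32}$.

Finally, $\|\langle h(x)\rangle_y-\bar y^j\|_4\le\|h(x)-\bar y^j\|_4\lesssim1$. Interpolating between $L^1$ and $L^4$ gives the claim. $\square$

Assume without loss of generality that $|O_j|\le1$. Let $|\alpha_j|\le\pi$ and $\sum_j\alpha_j=0$, and put
$$F_j=O_j(x_j)e^{i\alpha_jh(x_j)},\qquad G_j(y^j)=\langle F_j\rangle_{y^j}.$$
Adding $1$ to all coordinates of $y^j$ multiplies $G_j$ by $e^{i\alpha_j}$.

**Lemma 6.** *One has $\big|\mathbb E\prod_jF_j-\mathbb E\prod_jG_j(y^j)\big|\lesssim n^{-1/96}$.*

*Proof.* The function $F_j$ depends on the heights in a set $\mathcal B_j$ of faces at bounded distance from $x_j$. The possible values of a height differ by integers, so $\Lambda_j=2\sum_{x\in \mathcal B_j}h(x)$ dominates $F_j$. Likewise, $\sum_{l>j}\Lambda_l$ dominates $\prod_{l>j}F_l$. Repeated use of (3.1) gives
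$$\Big|\Big\langle\prod_jF_j\Big\rangle_y-\prod_j\langle F_j\rangle_y\Big|\le4\sum_{j<l}\langle\Lambda_j;\Lambda_l\rangle_y. \tag{6.2}$$
For $x\in \mathcal B_j$ and $x'\in \mathcal B_l$,
$$\mathbb E\langle h(x);h(x')\rangle_y=\mathbb E\big[(h(x)-\bar y^j)(h(x')-\bar y^l)\big]-\mathbb E\big[(\langle h(x)\rangle_y-\bar y^j)(\langle h(x')\rangle_y-\bar y^l)\big].$$
In the first term, (5.3) lets us replace $\bar y^j,\bar y^l$ by $h(\gamma_j),h(\gamma_l)$ at a cost $\lesssim n^{-1/8}$. What remains is negligible, by Lemma 3 and the mean value property of the logarithm. The second term is $\lesssim n^{-1/48}$ by Lemma 5. Thus (6.2) has expectation $\lesssim n^{-1/48}$.

It remains to replace $\langle F_j\rangle_y$ by $G_j(y^j)$. For any increasing $f$,
$$\frac{\partial}{\partial y^l_a}\langle f\rangle_y=\sigma^{-2}\langle f;h(z^l_a)\rangle_y\ge0.$$
Hence $\langle\Lambda_j\rangle_y$ dominates $\langle F_j\rangle_y$, as functions of $y$.

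Given $y^j$, the other observations are associated heights plus independent noises, so they are associated. The conditional mean of $\langle F_j\rangle_y$ given $y^j$ is $G_j(y^j)$. Applying (3.1) conditionally on $y^j$, and then Lemma 5, we get
$$\mathbb E\big|\langle F_j\rangle_y-G_j(y^j)\big|^2\le4\,\mathbb E\operatorname{Var}\big(\langle\Lambda_j\rangle_y\,\big|\,y^j\big)\le4\,\mathbb E\big(\langle\Lambda_j\rangle_y-2|\mathcal B_j|\bar y^j\big)^2\lesssim n^{-1/48}.$$
All factors have modulus at most $1$, so the lemma follows. $\square$

**Proposition 2.** *There is $c_0\in(0,1]$ such that, uniformly in the neutral charges $|\alpha_j|\le\pi$ and in $r\in[L/(4n),L/n]$,*
$$\mathbb E\prod_jF_j=\prod_j\mathbb E\big[F_je^{-i\alpha_jh(\gamma_j)}\big]\,\prod_{j<l}\Big(\frac{|x_j-x_l|}r\Big)^{g\alpha_j\alpha_l}+O(L^{-c_0}). \tag{6.3}$$

*Proof.* By neutrality, $\prod_jG_j(y^j)$ is invariant under common integer shifts. Lemma 6 and Proposition 1 therefore reduce the left side to
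$$\mathbb E\prod_jf_j(U+\Gamma_j),\qquad f_j(t)=\mathbb E\,G_j(t+\zeta^j).$$
The function $f_j$ is smooth, is bounded by $1$, and satisfies $f_j(t+1)=e^{i\alpha_j}f_j(t)$. Hence it has an absolutely convergent expansion $f_j(t)=\sum_{k}b_{j,k}e^{i(\alpha_j+2\pi k)t}$, with $|b_{j,k}|\le1$. Averaging over $U$ and $\Gamma$ gives
$$\sum_{k_1+\dots+k_p=0}\ \prod_jb_{j,k_j}\ \exp\Big\{-\frac12\operatorname{Var}\sum_j(\alpha_j+2\pi k_j)\Gamma_j\Big\}.$$
Since $|\alpha_j+2\pi k_j|\ge\pi|k_j|$, the bound (5.1) shows that the terms with $k\ne0$ sum to $O(n^{-g\pi^2/4})$. For $k=0$, the exponential equals the last product in (6.3).

Finally, (5.3) and (6.1) give
$$\mathbb E\big[F_je^{-i\alpha_jh(\gamma_j)}\big]=\mathbb E\big[G_j(y^j)e^{-i\alpha_j\bar y^j}\big]+O(n^{-1/9}).$$
By Proposition 1 and (5.1), the right side equals $b_{j,0}+O(n^{-1/9})$. $\square$

We now eliminate the radius $r$. Let $\gamma^{(r)}$ be uniform on the circle of radius $r$ about $0$, and set
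$$Z_O(\alpha;r)=r^{g\alpha^2/2}\,\mathbb E\big[O\,e^{i\alpha(h(0)-h(\gamma^{(r)}))}\big].$$
Translation by $x$ multiplies height differences by $\varepsilon(x)$, and neutrality gives $\sum_{j<l}\alpha_j\alpha_l=-\frac12\sum_j\alpha_j^2$. So (6.3) becomes
$$\mathbb E\prod_jF_j=\prod_jZ_{O_j}\big(\varepsilon(x_j)\alpha_j;r\big)\prod_{j<l}|x_j-x_l|^{g\alpha_j\alpha_l}+O(L^{-c_0}). \tag{6.4}$$
The left side does not depend on $r$.

Take the points $0$ and $(L,0)$ with $L$ odd, the charges $\alpha$ and $-\alpha$, and the observables $O$ and $1$. Given a large $r$, choose $L$ so that $2r\le L/n\le4r$. Then (6.4) applies to every radius $r'\in[r,2r]$. If $g\alpha^2\le c_0/2$, comparing two radii gives
$$\big|Z_O(\alpha;r)Z_1(\alpha;r)-Z_O(\alpha;r')Z_1(\alpha;r')\big|\le CL^{g\alpha^2-c_0}\le Cr^{-c_0/2}.$$
Summing over dyadic scales shows that $Z_O(\alpha;r)Z_1(\alpha;r)$ converges as $r\to\infty$, uniformly in such $\alpha$, at rate $r^{-c_0/2}$.

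First take $O=1$. Choose $r_0$ so that $|Z_1(\alpha;r)^2-Z_1(\alpha;r_0)^2|\le\frac14$ for all $r\ge r_0$. Then choose $\alpha_0\in(0,\pi)$ so that $g\alpha_0^2\le c_0/8$ and $|Z_1(\alpha;r_0)^2-1|\le\frac14$ for $|\alpha|\le\alpha_0$. It follows that $|Z_1(\alpha;r)^2-1|\le\frac12$ throughout this range.

The function $Z_1(\alpha;r)$ is continuous in $\alpha$ and equals $1$ at $\alpha=0$. It is therefore the principal square root of its square, and it converges at the same rate to a function $Z_1$ without zeros. Dividing, we find that $Z_O(\alpha;r)$ converges at that rate to a limit $Z_O(\alpha)$. The stated properties of $Z_O$ follow from uniform convergence.

Since $r\ge L^{1/2}$ and $g=\nu/(2\pi^2)$, equation (6.4) gives (2.1) with $c=c_0/4$. If instead $\max_j|\alpha_j|>\alpha_0$, then (5.1) bounds the main term of (6.3) by $n^{-g\alpha_0^2/4}$. This gives the last assertion. $\square$

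## 7. Proof of Theorem 2

In this section $k=q-1$, and constants may depend on $q$.

### 7.1. The Gibbs state

In $M\triangle M_0$, orient the edges of $M$ from black to white, and those of $M_0$ from white to black. Every horizontal step then goes left, and at least every second step is horizontal. Thus $M\triangle M_0$ consists of disjoint paths, each crossing every line exactly once.

The height $h_0$ of $M_0$ at the face $(t,u)$ is $u/2$ if the face is even, and $u/2+1/4$ if it is odd. The integer-valued function $N=h_0-h$ satisfies
$$N(t,u+1)-N(t,u)=\eta_{(t,u)}.$$
By (K1), almost surely $N(t,u)\to\pm\infty$ as $u\to\pm\infty$. Give the label $j$ to the path separating $N=j$ from $N=j+1$, and let it cross column $t$ at the edge $e(t,u_j(t))$. Then $\mathbb M$ becomes a measure on labelled families with $u_{j+1}\ge u_j+1$. It is invariant under shifts of the labels and under even translations.

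Define
$$u'_j=u_j+2kj.$$
This is a bijection onto the labelled families satisfying (2.2). Primes will refer to the new configuration, and $\mathbb M'$ denotes the image of $\mathbb M$. A shift of the new labels corresponds to a shift of the old labels combined with a vertical translation by $2k$. So $\mathbb M'$ is also invariant under label shifts and even translations.

Since $N(t,u)=\min\{j:u_j(t)\ge u\}$, and likewise for $N'$, we have
$$N'(t,v)=j\iff N(t,v-2kj)\le j\le N(t,v-2kj+2k). \tag{7.1}$$
In particular, each matching $M$ has exactly $W=1+N(0,2k)-N(0,0)$ labellings with $N'(0)=0$. The variable $W$ is a local observable with $\mathbb EW=q$. Hence $\mathbb M'/q$ is the product of a probability measure $\mathbb P_q$ on matchings and counting measure for $N'(0)$. The state $\mathbb P_q$ is invariant under even translations.

To check the Gibbs property, write formally
$$H(M)=H_{\rm vert}(M)+2\sum_{x\text{ odd}}\eta_x-\sum_x\eta_x\,\eta_{x+(0,1)},$$
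where $H_{\rm vert}$ counts the faces with two vertical dimers. Two such dimers are joined by an edge of $M_0$, so they lie on the same path. The first two terms are therefore sums over single paths, and are unchanged by our map. The last sum vanishes for $M'$, and the pairs it counts in $M$ become exactly the pairs at distance $2q-1$ in $M'$.

Thus the bijection carries finite modifications to finite modifications, and carries the differences of $\lambda H$ to those of the exponent in (2.3). Since $\mathbb P$ is Gibbs, so is $\mathbb P_q$.

### 7.2. The height variance

Write $X=(t,v)$, $\tilde X=(t,v/q)$ and $L=|\tilde X|$. Let $\tilde x$ be an even face in column $t$ nearest to $\tilde X$, and put $Y=h(\tilde x)-h(0)$.

We sample $\mathbb P_q$ by restricting $\mathbb M/q$ to $\{N'(0)=0\}$. The original matching then has law $(W/q)\,\mathbb P$, with bounded density. Apply Theorem 1 with the observables $W/q$ and $1$, and with charges of order $(\log L)^{-1/2}$. It shows that $Y/\sqrt{\log L}$ converges to a centered Gaussian of variance $2g$. By (K1), its first two moments converge too.

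Put $J=N'(X)-v/(2q)$, so that $h'(X)-h'(0)$ equals $-J$ plus a deterministic number. By (7.1),
$$qJ=-\big[h(t,v/q-2kJ)-h(0)\big]+O(1).$$
Let
$$\Xi=1+\sup_{u\in\mathbb Z}\frac{|h(\tilde x+(0,u))-h(\tilde x)|}{(1+|u|)^{1/2}}.$$
Summing fourth moments over $u$ and using (K1) gives $\|\Xi\|_4\le C$. Moreover,
$$|qJ+Y|\le C\,\Xi\,(1+|J|)^{1/2}.$$
This inequality first gives $|J|\le C(|Y|+\Xi^2)$, and then $\|qJ+Y\|_2\le C(\log L)^{1/4}$. Hence $\operatorname{Var}J=(2g/q^2+o(1))\log L$, which is (2.4).

### 7.3. The dimer correlation

Let $X$ be even, so that $\mathbf 1_{e(X)}=1-\eta_X$. Set $x^{(j)}=(t,v-2kj)$. For an even face $x$ in column $t$ and $a\in v/2+\mathbb Z$, define
$$P_x(a)=\mathbb E\big[\eta_0\eta_x\mathbf 1_{\{h(x)-h(0)=a\}}\big],\qquad\hat P_x(\alpha)=\mathbb E\big[\eta_0\eta_xe^{i\alpha(h(x)-h(0))}\big].$$
Give the label $0$ to the path through $e(0)$. This yields $q\,\mathbb E_q\eta_0=\mathbb E\eta_0=3/4$, and
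$$q\,\mathbb E_q[\eta_0\eta_X]=\sum_j\mathbb M\big(u_0(0)=0,\ u_j(t)=v-2kj\big)=\sum_jP_{x^{(j)}}(v/2-qj). \tag{7.2}$$

Let $d_j=|j-v/(2q)|$. If $d_j\le L^{c'/2}$, Theorem 1 gives $\hat P_{x^{(j)}}=\hat P_{\tilde x}+O(L^{-c'})$, uniformly on $[-\pi,\pi]$. By Fourier inversion, $P_{x^{(j)}}=P_{\tilde x}+O(L^{-c'})$.

If $d_j>L^{c'/2}$, then (K1) bounds both $P_{x^{(j)}}(v/2-qj)$ and $P_{\tilde x}(v/2-qj)$ by $Cd_j^{-4}\log^2(L+d_j)$. We may therefore replace every $x^{(j)}$ in (7.2) by $\tilde x$, with a total error $O(L^{-c'/2})$.

The resulting sum selects one residue class modulo $q$:
$$\sum_jP_{\tilde x}(v/2-qj)=\frac1q\sum_{-q/2<m\le q/2}e^{-i\pi mv/q}\,\hat P_{\tilde x}(2\pi m/q).$$
The term $m=0$ accounts for $(\mathbb E_q\eta_0)^2$, up to $O(L^{-c})$. Applying Theorem 1 to the other terms gives
$$\mathbb E_q[\mathbf 1_{e(0)};\mathbf 1_{e(X)}]=\frac2{q^2}\sum_{1\le m\le\alpha_0q/(2\pi)}\big|Z_{\eta_0}(2\pi m/q)\big|^2\,\frac{\cos(\pi mv/q)}{L^{2m^2A/q^2}}+O(L^{-c'/2}).$$
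The function $Z_{\eta_0}$ is continuous and equals $3/4$ at the origin. For large $q$, the first $m_0$ coefficients are therefore strictly positive, and $2(m_0+1)^2A/q^2\le c'/2$. This proves (2.5). $\square$

## Appendix A. A martingale lemma

Matrices carry the Hilbert–Schmidt norm. For covariance matrices $B,B'\ge I/2$, Pinsker's inequality and the formula for the Gaussian relative entropy give
$$d_{TV}\big(\mathcal N(a,B),\mathcal N(a',B')\big)\le C\big(|a-a'|+\|B-B'\|\big), \tag{A.1}$$
with $C$ independent of the dimension.

The next lemma adapts Lindeberg's method as in [Bo]. It uses the realized quadratic variation, as in [Mc].

**Lemma 7.** *Let $S_0,\dots,S_K$ be random vectors adapted to a filtration $(\mathcal F_k)$, with increments $D_k$, and let $Q=\sum_kD_kD_k^T$. Let $\Sigma\ge0$ be deterministic, and let $\xi$ be an independent standard Gaussian vector. With a universal constant $C$,*
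$$d_{TV}\big(S_K+\xi,\ S_0+(I+\Sigma)^{1/2}\xi\big)\le C\Big(\sum_k\mathbb E\big|\mathbb E[D_k|\mathcal F_{k-1}]\big|+\sum_k\mathbb E|D_k|^3+\mathbb E\|Q-\Sigma\|\Big).$$

*Proof.* Fix a function $\Phi$ with $|\Phi|\le1$, and let $u(a,B)=\mathbb E\,\Phi(a+B^{1/2}\xi)$. For $B\ge I/4$, the $j$-th derivative of $u$ in $a$ along a vector $D$ is at most $C_j|D|^j$. The derivative in $B$ along $DD^T$ equals half the second derivative along $D$.

Suppose that $B\ge I/2$ and $|D|\le\frac12$. The second-order terms in Taylor's formula then cancel, and
$$\big|u(a+D,B-DD^T)-u(a,B)-\nabla u(a,B)\cdot D\big|\le C|D|^3. \tag{A.2}$$

Put $B_k=I+\Sigma-\sum_{l\le k}D_lD_l^T$. The events $E_k=\{B_k\ge I/2\}$ are decreasing, and $E_0$ is certain. Let $u_k=u(S_k,B_k)\mathbf 1_{E_k}$. Then
$$\big|u_k-u_{k-1}-\mathbf 1_{E_{k-1}}\nabla u(S_{k-1},B_{k-1})\cdot D_k\big|\le C|D_k|^3+\mathbf 1_{E_{k-1}\setminus E_k}.$$
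This follows from (A.2) if $|D_k|\le\frac12$, and from the bounds on $u$ and $\nabla u$ otherwise.

Take expectations and sum over $k$. The gradient is bounded and $\mathcal F_{k-1}$-measurable. Hence $|\mathbb Eu_K-\mathbb Eu_0|$ is at most $C$ times the first two sums in the statement, plus
$$\mathbb P(E_K^c)\le2\,\mathbb E\|Q-\Sigma\|.$$
Finally, $\mathbb Eu_0=\mathbb E\,\Phi(S_0+(I+\Sigma)^{1/2}\xi)$. Since $B_K=I+\Sigma-Q$, the bound (A.1) gives $|\mathbb Eu_K-\mathbb E\,\Phi(S_K+\xi)|\le C\,\mathbb E\|Q-\Sigma\|$. $\square$
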